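\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}

\title[A profinite telescope]{Hyperbolic Coxeter groups through a profinite telescope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a word hyperbolic Coxeter group has the same finite quotients as another Coxeter group, and show that this can be decided from the two diagrams. One-ended hyperbolic Coxeter groups turn out to be profinitely rigid among all Coxeter groups, and so do two large families that include non-hyperbolic groups.

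Our main tool extends the Herwig--Lascar theorem from free groups to convex-cocompact subgroups of virtually compact special groups.
\end{abstract}

\maketitle

\section{Introduction}

Seen through its finite quotients, an infinite group is a blurry object. By a theorem of Bridson and Wilton \cite{BW}, no algorithm decides whether two finitely presented, residually finite groups have isomorphic profinite completions. One may hope for a sharper picture among Coxeter groups. Santos Rego and Schwer \cite{SRS} arranged all Coxeter systems of finite rank into a galaxy, layered by rank, and showed that finite quotients tell apart the groups in the first three layers.

In this paper we look at the word hyperbolic groups in all layers at once. We ask which Coxeter groups share their profinite completions, and whether an algorithm can recognize them. The second question is the \emph{profinite isomorphism problem} for hyperbolic Coxeter groups. We answer both. Much of the work only needs the system to be \emph{affine-free}, that is, to have no irreducible affine subdiagram of rank at least three. All hyperbolic Coxeter groups and all those of FC type are affine-free.

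\subsection{Profinite rigidity}
Call a Coxeter group $W$ \emph{profinitely rigid} if every Coxeter group $W'$ with $\wh{W'}\cong\wh W$ is isomorphic to $W$. Hughes, M\"oller and Varghese \cite{HMV} proved this for several explicit families, such as the reflection groups of regular hyperbolic polygons and of compact hyperbolic simplices. For hyperbolic groups of FC type they proved it up to finite ambiguity. Our first theorem treats all one-ended hyperbolic Coxeter groups.

\begin{thm}[Rigid regions of the galaxy]\label{thm:A}
Let $(W,S)$ be a Coxeter system of finite rank. Then $W$ is profinitely rigid in each of the following cases.
\begin{enumerate}[(i)]
\item $W$ is hyperbolic and one-ended. (See Corollary~\ref{cor:oneended}.)
\item $(W,S)$ is affine-free, and every subset of $S$ that separates the defining graph has finite centralizer in $W$. (See Theorem~\ref{thm:rigid}.)
\item $(W,S)$ is affine-free and all its finite labels are even. (See Proposition~\ref{prop:even}.)
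\end{enumerate}
In cases (i) and (ii), every isomorphism $\wh{W'}\to\wh W$ is a limit of isomorphisms $W'\to W$.
\end{thm}

\subsection{The profinite isomorphism problem}
For groups with more than one end, the classification uses the following relation.

\begin{dfn}[Matchings]
A \emph{matching} between $W$ and $W'$ is a pair of injective homomorphisms $f\colon W'\to W$ and $g\colon W\to W'$ such that, on each finite subgroup of its domain, each of $fg$ and $gf$ agrees with some inner automorphism.
\end{dfn}

\begin{thm}[Profinite classification of hyperbolic Coxeter groups]\label{thm:B}
Let $W$ and $W'$ be Coxeter groups of finite rank, with $W$ hyperbolic. Then $\wh W\cong\wh{W'}$ if and only if there is a matching between $W$ and $W'$. There is an algorithm which decides from the two Coxeter matrices whether this is the case. (See Theorem~\ref{thm:class} and Corollary~\ref{cor:decide}.)
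\end{thm}

The `only if' part holds whenever $W$ is affine-free (Theorem~\ref{thm:matching}). We prove nothing about groups $W$ that are not affine-free; see Question~\ref{q:affine}.

\subsection{The methods and where they come from}
We start from an idea in \cite[Section~4.3]{SRS}: locate the dihedral subgroups of one Coxeter group inside the completion of the other, and match the maximal spherical parabolics. In higher rank the list of these subgroups no longer determines the group, as one sees by permuting the angles of a polygon. So we also record their relative positions in $\wh W$. These form a profinite solution to a finite system of coset conditions, and we show that such solutions can be approximated by solutions in $W$. This is our telescope: it turns an isomorphism of completions into embeddings of the groups themselves.

The approximation theorem is deduced from the case of free groups, due to Herwig and Lascar \cite{HL}. It uses the canonical retraction of Haglund and Wise \cite{HW08} in the form of Shepherd's imitator \cite{She23}. Our control of finite subgroups rests on a theorem of Boggi and Zalesskii \cite{BZ}. The measure of complexity in Section~\ref{sub:full} is modelled on the one used by Huang and Przytycki \cite{HP}. Comparing structures by counting homomorphisms goes back to Lov\'asz \cite{Lov}. We use neither the twist conjecture nor a solution of the abstract isomorphism problem.

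\subsection{Plan of the paper}
Section~\ref{sec:prelim} states the results we quote. Coset systems are studied in Section~\ref{sec:telescope}. Section~\ref{sec:observe} produces matchings and proves Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:history} surveys earlier work and poses two questions.

\section{Preliminaries}\label{sec:prelim}

All Coxeter systems have finite rank, and \cite{Dav} is our general reference. For $T\subseteq S$ we write $W_T=\langle T\rangle$, and we call $T$ \emph{spherical} if $W_T$ is finite. The set of maximal spherical subsets of $S$ is denoted by $\J$. Every subgroup of $W$ lies in a smallest parabolic subgroup, its \emph{parabolic closure}. Elements of $W$ are also called \emph{chambers}. The word distance $d(v,w)$ is the number of walls separating $v$ from $w$. By Moussong's theorem, $W$ is hyperbolic if and only if it contains no $\Z^2$.

\begin{thm}[{Finite subgroups \cite[Section~12.3]{Dav}, \cite[Theorem~1.9]{BMMN}}]\label{thm:finite}
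Every finite subgroup of $W$ is conjugate into some $W_J$ with $J\in\J$. These groups are pairwise non-conjugate maximal finite subgroups. Each fixes a single point of the Davis complex, and hence is its own normalizer.
\end{thm}

\begin{thm}[Reflection subgroups \cite{Deo89,Dye}]\label{thm:dyer}
Let $R\le W$ be generated by reflections, and let $D$ be the set of chambers not separated from $1$ by any wall of $R$. Then $W=\bigsqcup_{r\in R}rD$, and
\[ S_R=R\cap\{csc^{-1}\mid c\in D,\ s\in S\} \]
is a Coxeter generating set for $R$.
\end{thm}

The \emph{defining graph} has vertex set $S$ and an edge for each pair with finite label. A possibly empty subset $T\subseteq S$ is \emph{separating} if its removal leaves at least two components. In that case $W$ is a nontrivial amalgam over $W_T$.

\begin{thm}[Visual splittings \cite{MT}]\label{thm:visual}
If $W$ is a nontrivial amalgam over a subgroup $C$, then $S$ has a separating subset contained in a conjugate of $C$. Repeated splitting along spherical separating subsets expresses $W$ as the fundamental group of a finite tree of groups, whose edge groups are finite and whose vertex groups are finite or one-ended groups $W_T$.
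\end{thm}

\begin{lem}[Being affine-free is inherited]\label{lem:inherit}
If $(W,S)$ is affine-free and $W'$ embeds in $W$, then every Coxeter system $(W',S')$ is affine-free.
\end{lem}

\begin{proof}
We use two known facts. First, if $I\subseteq S$ has no spherical component, then $N_W(W_I)=W_I\times W_{I^\perp}$, where $I^\perp$ is the set of generators outside $I$ commuting with $I$ \cite{Deo82}. Second, in an irreducible affine-free Coxeter group, a free abelian subgroup of rank at least two has a finite index subgroup inside a proper parabolic \cite[Theorem~6.8.2]{Kra}.

Suppose $P\le W$ is isomorphic to an irreducible affine Coxeter group of rank at least three. Then $P=\Lambda\rtimes P_0$, with $P_0$ nonabelian and acting faithfully on the lattice $\Lambda$. Choose $m\ge1$ so that the parabolic closure of $m\Lambda$ has least possible rank. After conjugating, this closure is some $W_I$. Let $\Lambda_j$ be the projection of $m\Lambda$ to the irreducible factor $W_{I_j}$ of $W_I$. By the choice of $m$, no finite index subgroup of $\Lambda_j$ lies in a proper parabolic of $W_{I_j}$. So $I_j$ is not spherical and $\Lambda_j$ has rank one.

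As $P$ normalizes $m\Lambda$, it normalizes $W_I$ and therefore each $W_{I_j}$. Thus the $P$-module $\Lambda\otimes\mathbb Q$ embeds in a sum of one-dimensional modules. This makes $P_0$ abelian, a contradiction.
\end{proof}

We turn to cube complexes. A subgroup of a group acting on a CAT(0) cube complex is \emph{convex-cocompact} if it acts cocompactly on a nonempty convex subcomplex. An action is \emph{virtually special} if some finite index subgroup acts freely with special quotient.

\begin{thm}[Cubulation \cite{NR,CM,HW10}]\label{thm:cubes}
An affine-free Coxeter group has a proper, cocompact, virtually special action on a locally finite CAT(0) cube complex $X$. The hyperplanes of $X$ correspond equivariantly to the walls. Two of them cross exactly when all four intersections of their half-spaces contain chambers, that is, when the two reflections generate a finite group.
\end{thm}

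A nonpositively curved cube complex $Z$ is \emph{directly special} if its hyperplanes are two-sided, no two edge-ends at a vertex are dual to the same hyperplane, and any two edges at a vertex that are dual to crossing hyperplanes span a square. Call a connected, locally convex subcomplex $Y\subseteq Z$ \emph{clean} if it contains every edge that has a vertex in $Y$ and is dual to a hyperplane crossing $Y$.

\begin{thm}[{Clean covers \cite[Corollary~4.8]{She23}}]\label{thm:clean}
Given finitely many local isometries $Y_i\to Z_0$ of compact virtually special cube complexes, there is a finite, regular, directly special cover $Z\to Z_0$ in which all elevations of the $Y_i$ are embedded and clean.
\end{thm}

Virtually compact special groups are residually finite, good in the sense of Serre, and virtually of type F; see \cite[Section~3]{MZ}. So the main theorem of \cite{BZ} applies to them.

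\begin{thm}[Finite $p$-subgroups \cite{BZ}]\label{thm:BZ}
Let $G$ be virtually compact special and $p$ a prime. The inclusion $G\to\wh G$ induces a bijection on conjugacy classes of finite $p$-subgroups. The centralizer and normalizer in $\wh G$ of a finite $p$-subgroup of $G$ are the closures of its centralizer and normalizer in $G$.
\end{thm}

A bar denotes closure in the profinite completion. Convergence of homomorphisms is pointwise. For a finitely generated source, $f_n\to\varphi$ thus means that $f_n$ and $\varphi$ eventually agree modulo any given open normal subgroup. A finitely generated profinite group is Hopfian and has a compact metrizable automorphism group. Finitely generated groups with the same finite quotients have isomorphic completions. See \cite{RZ} for these facts.

\section{Building the telescope}\label{sec:telescope}

\subsection{Coset systems}

\begin{dfn}[Tame families]
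A \emph{coset system} over a finitely generated, residually finite group $G$ is a finite list of conditions $x_u^{-1}x_v\in cH$ on finitely many unknowns, where $c\in G$ and $H\le G$ may vary with the condition. A \emph{profinite solution} is a tuple in $\wh G$ satisfying the conditions $x_u^{-1}x_v\in c\ol H$. A family of subgroups is \emph{tame} if, for every coset system with subgroups from this family, every profinite solution is a limit of solutions in $G$.
\end{dfn}

A tame family containing the trivial subgroup remains tame when we add all conjugates of its members. Indeed, $x_u^{-1}x_v\in c\,dHd^{-1}$ can be rewritten, with a new unknown, as $x_v^{-1}x_w=d$ and $x_u^{-1}x_w\in cdH$.

\begin{lem}[Passing to finite index]\label{lem:index}
Let $K$ be a normal subgroup of finite index in $G$. A family $\mathcal H$ is tame in $G$ provided that $\{K\cap gHg^{-1}\mid H\in\mathcal H,\ g\in G\}$ is tame in $K$.
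\end{lem}

\begin{proof}
Write a profinite solution as $x_v=k_vg_v$ with $k_v\in\wh K$ and $g_v\in G$. A condition then says that $k_u^{-1}k_v$ lies in the closure of $g_ucHg_v^{-1}$. As $\wh K$ is open, it lies in the closure of $K\cap g_ucHg_v^{-1}$, which is a left coset of $K\cap g_vHg_v^{-1}$. Now approximate the $k_v$.
\end{proof}

\begin{thm}[Herwig--Lascar]\label{thm:HL}
The finitely generated subgroups of a finitely generated virtually free group form a tame family.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:index} we may assume that the group is free. Theorem~3.3 of \cite{HL} concerns finite systems of conditions $x_v\in x_ucH$ and $x_v\in cH$, with each $H$ finitely generated. It says that such a system has a solution, provided it has one whenever the subgroups are replaced by finite index overgroups. Apply this to the given system, together with conditions prescribing the unknowns modulo a normal subgroup of finite index.
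\end{proof}

\subsection{Right-angled Coxeter groups}

\begin{prop}[Standard parabolics are tame]\label{prop:racg}
In a right-angled Coxeter system $(A,S)$ the family of all $A_T$, $T\subseteq S$, is tame.
\end{prop}

\begin{proof}
We may assume that all constants $c$ are trivial. Indeed, after adding unknowns, the only conditions with a constant are of the form $x_u^{-1}x_v=s$ with $s\in S$. Near the given profinite solution, such a condition is equivalent to $x_u^{-1}x_v\in A_{\{s\}}$.

So let $(x_v)$ be a profinite solution of conditions $x_{u_i}^{-1}x_{v_i}\in A_{T_i}$, $i\in I$, and let $U\le\wh A$ be open and normal. We find a solution congruent to $(x_v)$ modulo $U$ by induction on $|S|$. The case $S=\varnothing$ is trivial.

\smallskip\noindent\emph{Step 1: splitting off a generator.}
Pick $s\in S$. Let $L$ be the set of other generators commuting with $s$, and put $B=A_{S\setminus\{s\}}$ and $B_i=A_{T_i\setminus\{s\}}$. Killing $s$ retracts $A$ onto $B$. Hence $\wh A=\mathcal K\rtimes\wh B$, where $\mathcal K$ is topologically generated by the $bsb^{-1}$ with $b\in B$. Write $x_v=k_vy_v$ accordingly. Define compact subsets of $\wh B$ by
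\[
\Omega_i=y_{u_i}\ol{B_i}\,\ol{A_L}\quad\text{if } s\in T_i,\qquad \Omega_i=\varnothing\quad\text{if } s\notin T_i .
\]
If $s\in T_i$, then $A_{T_i}=\langle bsb^{-1}\mid b\in B_i\rangle\rtimes B_i$. Otherwise $A_{T_i}=B_i$. Compare this with the identity
\begin{equation}\label{eq:split}
x_u^{-1}x_v=\bigl(y_u^{-1}\,k_u^{-1}k_v\,y_u\bigr)\bigl(y_u^{-1}y_v\bigr).
\end{equation}
We find that $y_{u_i}^{-1}y_{v_i}\in\ol{B_i}$, and that $k_{u_i}^{-1}k_{v_i}$ lies in the closed subgroup generated by $\{zsz^{-1}\mid z\in\Omega_i\}$.

\smallskip\noindent\emph{Step 2: solving in a free product.}
Let $N_0=U\cap\wh B$. By compactness, $\wh B$ has an open normal subgroup $N\le N_0$ such that
\begin{equation}\label{eq:compact}
\bigcap_{i\in I'}\Omega_iN\subseteq\Bigl(\bigcap_{i\in I'}\Omega_i\Bigr)N_0\qquad\text{for all } I'\subseteq I .
\end{equation}
An intersection over the empty index set is understood to be $\wh B$. Let $F$ be the free product of groups of order two with one generator $[z]$ for each of the finitely many cosets $z\ol{A_L}N\subseteq\wh B$. The group $\wh B/N$ permutes these generators, and $L$ fixes $[1]$. So $s\mapsto[1]$ and $b\mapsto bN$ define a continuous homomorphism $\pi\colon\wh A\to\wh F\rtimes\wh B/N$, with $\pi(zsz^{-1})=[z]$. The rule $[z]\mapsto zsz^{-1}U$ defines a homomorphism $q\colon\wh F\to\wh A/U$, and $q\pi(k)=kU$ for $k\in\mathcal K$.

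Put $F_i=\langle[z]\mid z\in\Omega_i\rangle$. By Step~1 we have $\pi(k_{u_i})^{-1}\pi(k_{v_i})\in\ol{F_i}$. Theorem~\ref{thm:HL} gives $p_v\in F$ with
\[ q(p_v)=k_vU\qquad\text{and}\qquad p_{u_i}^{-1}p_{v_i}\in F_i . \]

\smallskip\noindent\emph{Step 3: lifting the letters.}
The Cayley graph of $F$ is a tree. Consider the finite subtree spanned by $1$ and the $p_v$. For an edge $\varepsilon$ of this subtree, with label $[z]$, let $I(\varepsilon)$ be the set of $i$ such that $\varepsilon$ lies between $p_{u_i}$ and $p_{v_i}$. Then $z\in\Omega_iN$ for all $i\in I(\varepsilon)$, and in particular $s\in T_i$ for these $i$. By \eqref{eq:compact} there is a $z_\varepsilon\in zN_0$ lying in $\Omega_i$ for all $i\in I(\varepsilon)$. For each such $i$ choose $w_{\varepsilon,i}\in\wh B$ with
\[ y_{u_i}^{-1}w_{\varepsilon,i}\in\ol{B_i}\qquad\text{and}\qquad w_{\varepsilon,i}^{-1}z_\varepsilon\in\ol{A_L}. \]
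Together with $y_{u_i}^{-1}y_{v_i}\in\ol{B_i}$, this is a profinite solution of a coset system over $B$. By induction that system has a solution $y'_v,z'_\varepsilon,w'_{\varepsilon,i}\in B$ congruent to it modulo $N_0$.

Let $k'_v$ be the product of the involutions $z'_\varepsilon s(z'_\varepsilon)^{-1}$ along the geodesic from $1$ to $p_v$, and put $x'_v=k'_vy'_v$. Then $k'_vU=q(p_v)$, so $x'_vU=x_vU$. The element $(k'_{u_i})^{-1}k'_{v_i}$ is the corresponding product along the geodesic from $p_{u_i}$ to $p_{v_i}$. Each of its factors equals $w'_{\varepsilon,i}s(w'_{\varepsilon,i})^{-1}$, and so lies in $y'_{u_i}A_{T_i}(y'_{u_i})^{-1}$. By \eqref{eq:split}, the tuple $(x'_v)$ is a solution.
\end{proof}

\subsection{Special cube complexes}

Let $Z$ be a compact directly special cube complex, with universal cover $X$ and deck group $K$. Let $A$ be the right-angled Coxeter group generated by the hyperplanes of $Z$, where two generators commute if they cross. Label each edge of $X$ by its hyperplane in $Z$. The label of an edge path, read in $A$, depends only on the endpoints of the path.

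For a vertex $x\in X$ and a generator $a$, let $x\cdot a$ be the other end of the edge at $x$ labelled $a$. If there is no such edge, let $x\cdot a=x$.

\begin{lem}[The imitator, after \cite{HW08,She23}]\label{lem:imitator}
This defines a right action of $A$ on the vertices of $X$ which commutes with $K$. If $Y\subseteq Z$ is clean and $T$ is the set of hyperplanes crossing $Y$, then $A_T$ preserves the vertex set of each component of the preimage of $Y$.
\end{lem}

\begin{proof}
Each generator acts as an involution. Let $a$ and $b$ cross. If both label edges at $x$, these edges span a square. If only $a$ does, then there is no $b$-edge at $x\cdot a$ either, since it would span a square with the $a$-edge. In all cases $x\cdot ab=x\cdot ba$. The other claims follow from the definitions.
\end{proof}

\begin{thm}[Convex subgroups are tame]\label{thm:tame}
Let $G$ have a proper, cocompact, virtually special action on a CAT(0) cube complex $X$. Then its convex-cocompact subgroups form a tame family.
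\end{thm}

\begin{proof}
It is enough to treat finitely many subgroups at a time. By Lemma~\ref{lem:index} we may assume that $G$ acts freely with special quotient. By Theorem~\ref{thm:clean} and Lemma~\ref{lem:index} again, we may assume that $G=K$ is as above, and that each subgroup $H$ in the system is the stabilizer of a component $\widetilde Y$ of the preimage of a clean subcomplex $Y$.

Fix a vertex $o\in X$. The label of a path from $o$ to $ko$ defines a homomorphism $\iota\colon K\to A$. The subgroup $A_1=\{a\mid o\cdot a\in Ko\}$ has finite index in $A$. The rule $o\cdot a=\rho(a)o$ defines a homomorphism $\rho\colon A_1\to K$ with $\rho\iota=\mathrm{id}$.

Given $H$, let $d$ be the label of a path from $o$ to a vertex $y\in\widetilde Y$, and let $T$ be the set of hyperplanes crossing $Y$. Then $\iota(H)\le dA_Td^{-1}$. Conversely, let $a=dtd^{-1}\in A_1$ with $t\in A_T$. Then $\rho(a)y=y\cdot t$ lies in $\widetilde Y$, so $\rho(a)\in H$.

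Now $\wh\iota$ turns a profinite solution of the conditions $x_u^{-1}x_v\in cH$ into one of the conditions $x_u^{-1}x_v\in\iota(c)\,dA_Td^{-1}$. By Proposition~\ref{prop:racg} the latter is a limit of solutions in $A$. These eventually lie in $A_1$, since $\ol{A_1}$ is open. Their images under $\rho$ solve the original system and converge to the given solution.
\end{proof}

\section{Observing the galaxy}\label{sec:observe}

In Sections~\ref{sub:approx}--\ref{sub:rigid} the system $(W,S)$ is affine-free, and $X$ is the cube complex from Theorem~\ref{thm:cubes}.

\subsection{From profinite isomorphisms to matchings}\label{sub:approx}

\begin{lem}[Centralizers are convex]\label{lem:convex}
Let $C\le W$ be finite. Every subgroup $N$ with $C_W(C)\le N\le N_W(C)$ is convex-cocompact. It is virtually compact special, and $\ol N=\wh N$.
\end{lem}

\begin{proof}
The parabolic closure $P$ of $C$ is finite, and $C_W(P)\le N\le N_W(P)$. So $N$ has finite index in $N_W(P)$. The hyperplanes of the reflections in $P$ cross pairwise. Hence their carriers meet in a nonempty convex subcomplex $Y$, where $Y=X$ if $P=1$. There are finitely many $W$-orbits of pairs consisting of a vertex and a set of hyperplanes adjacent to it. So $N_W(P)$, and with it $N$, acts cocompactly on $Y$.

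A complex admitting a local isometry to a special complex is special, so $N$ is virtually compact special. All finite index subgroups of $N$ are convex-cocompact, hence separable in $W$ \cite[Corollary~7.9]{HW08}. Therefore $\ol N=\wh N$.
\end{proof}

The next lemma is proved by the induction that \cite{BZ} uses for solvable subgroups.

\begin{lem}[Dihedral subgroups]\label{lem:dihedral}
Every finite solvable subgroup $C\le\wh W$ is conjugate into $W$.
\end{lem}

\begin{proof}
Take normal subgroups $1=C_0\le\dots\le C_k=C$ of $C$ whose successive quotients have prime power order. We conjugate $C$ so as to arrange, by induction on $i$, that
\[ C_i\le W\quad\text{and}\quad C\le\ol{N_i},\qquad\text{where } N_i=\bigcap_{j\le i}N_W(C_j). \]
This is trivial for $i=0$. Assume it for $i$. By Lemma~\ref{lem:convex}, the group $N_i/C_i$ is virtually compact special, with completion $\ol{N_i}/C_i$. Apply Theorem~\ref{thm:BZ} to $C_{i+1}/C_i$. After conjugating by an element of $\ol{N_i}$, which normalizes $C_0,\dots,C_i$, we have $C_{i+1}\le N_i$. Moreover $C/C_i$ normalizes $C_{i+1}/C_i$, so it lies in the closure of $N_{i+1}/C_i$.
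\end{proof}

\begin{lem}[Conjugating involutions]\label{lem:conj}
Let $a_1,\dots,a_k,b_1,\dots,b_k\in W$ have order at most two. Every $x\in\wh W$ with $xa_ix^{-1}=b_i$ for all $i$ is a limit of elements of $W$ with the same property.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:BZ} there are $c_i\in W$ with $c_ia_ic_i^{-1}=b_i$, and $x\in c_i\ol{C_W(a_i)}$. So $(1,x)$ is a profinite solution of the conditions $x_0^{-1}x_1\in c_iC_W(a_i)$. Apply Lemma~\ref{lem:convex} and Theorem~\ref{thm:tame}.
\end{proof}

\begin{thm}[Approximation]\label{thm:approx}
Let $(W',S')$ be any Coxeter system. Every homomorphism $\varphi\colon W'\to\wh W$ is a limit of homomorphisms $W'\to W$.
\end{thm}

\begin{proof}
Let $e$ be a vertex or an edge of the defining graph of $S'$. By Lemma~\ref{lem:dihedral} there are $x_e\in\wh W$ and $\psi_e\colon W'_e\to W$ with $\varphi(w)=x_e\psi_e(w)x_e^{-1}$ for $w\in W'_e$. If $s$ is a vertex of the edge $e$, then $x_s^{-1}x_e$ conjugates $\psi_e(s)$ to $\psi_s(s)$. By Lemma~\ref{lem:conj}, the elements of $W$ that do so form a coset $c_{s,e}C_W(\psi_e(s))$ whose closure contains $x_s^{-1}x_e$.

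This is a profinite solution of a coset system with convex-cocompact subgroups. Let $(x'_e)$ be a solution in $W$, and put $f(s)=x'_s\psi_s(s)(x'_s)^{-1}$. On each edge $e$ the map $f$ is the conjugate of $\psi_e$ by $x'_e$. So it respects all Coxeter relations and defines a homomorphism. By Theorem~\ref{thm:tame} we can let $(x'_e)$ tend to $(x_e)$, and then $f$ tends to $\varphi$.
\end{proof}

\begin{lem}[Good approximations are injective]\label{lem:inj}
Suppose that homomorphisms $f_n\colon G\to H$ between Coxeter groups converge to an isomorphism $\varphi\colon\wh G\to\wh H$. Then $f_n$ is injective for large $n$.
\end{lem}

\begin{proof}
Being finitely generated and linear, $G$ has a normal subgroup $G_0$ of finite index which is residually $p$ for some prime $p$. Let $U=\wh{G_0}$ and $U^*=\ol{[U,U]U^p}$. The latter is open and normal in $\wh G$. For large $n$, the endomorphism $\theta=\varphi^{-1}\wh{f_n}$ induces the identity on $\wh G/U^*$. Hence $\ker\theta\le U$ and $\theta(U)\le U$. On the maximal pro-$p$ quotient of $U$, the map $\theta$ is onto modulo the Frattini subgroup. So it is onto, and therefore bijective. As $G_0$ embeds in that quotient, $f_n$ is injective.
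\end{proof}

\begin{thm}[Matchings exist]\label{thm:matching}
Let $W'$ be a Coxeter group and $\varphi\colon\wh{W'}\to\wh W$ an isomorphism. Then $W'$ is affine-free, and there are matchings $(f_n,g_n)$ with $f_n\to\varphi$ and $g_n\to\varphi^{-1}$.
\end{thm}

\begin{proof}
Theorem~\ref{thm:approx} and Lemma~\ref{lem:inj} give embeddings $f_n\to\varphi$. By Lemma~\ref{lem:inherit}, $W'$ is affine-free, so we also get embeddings $g_n\to\varphi^{-1}$. Then $f_ng_n\to\mathrm{id}$.

Let $J\in\J$. There are finitely many $W$-conjugacy classes of homomorphisms $W_J\to W$. Their orbits under $\wh W$ are compact, and pairwise disjoint by Lemma~\ref{lem:conj}. So for large $n$ the restriction of $f_ng_n$ to $W_J$ is $W$-conjugate to the inclusion. The same argument applies to $g_nf_n$. By Theorem~\ref{thm:finite}, $(f_n,g_n)$ is a matching for large $n$.
\end{proof}

\subsection{Full subgroups and their corners}\label{sub:full}

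\begin{dfn}[Full subgroups]
A subgroup $R\le W$ is \emph{full} if it is generated by finitely many finite subgroups, its maximal finite subgroups are maximal finite in $W$, and the inclusion induces a bijection on conjugacy classes of maximal finite subgroups. An embedding $h\colon W\to W$ is \emph{full} if $h(W_J)$ is conjugate to $W_J$ for all $J\in\J$.
\end{dfn}

Full embeddings are closed under composition and have full images. If $(f,g)$ is a matching, then $fg$ is full, and so is $f(W')$. To see the latter, let $M'\le W'$ be maximal finite and $f(M')\le M$ with $M$ finite. Then $g(M)$ contains the maximal finite subgroup $gf(M')$, so $M=f(M')$. By symmetry, $f$ and $g$ induce maps on classes of maximal finite subgroups, and these maps are mutually inverse.

A full subgroup $R$ is generated by finite parabolics, hence by reflections. Let $D$ and $S_R$ be as in Theorem~\ref{thm:dyer}.

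\begin{lem}[Corners]\label{lem:corners}
Let $R$ be full and $J\in\J$. There is a unique chamber $c_J\in D$ such that $\{w\mid wW_Jw^{-1}\le R\}=Rc_J$. The sets $c_JJc_J^{-1}$ are precisely the maximal spherical subsets of $S_R$.
\end{lem}

\begin{proof}
The conjugates of $W_J$ inside $R$ form exactly one $R$-conjugacy class, and $W_J$ is its own normalizer. So the given set is a single right coset of $R$, and it meets $D$ once. We have $c_JJc_J^{-1}\subseteq S_R$ by the definition of $S_R$. These sets generate maximal finite subgroups of $R$, one from each class. Now apply Theorem~\ref{thm:finite} to $(R,S_R)$.
\end{proof}

We call the $c_J$ the \emph{corners} of $R$, and $\sigma(R)=\sum_{J,J'\in\J}d(c_J,c_{J'})$ its \emph{spread}. As $R$ is generated by the sets $c_JJc_J^{-1}$, the full subgroups of bounded spread fall into finitely many conjugacy classes.

\begin{lem}[Smaller groups spread further]\label{lem:spread}
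If $R'\lneq R$ are full subgroups of $W$, then $\sigma(R')>\sigma(R)$.
\end{lem}

\begin{proof}
Consider the folding $W\to D$ given by $rc\mapsto c$ for $r\in R$ and $c\in D$. It identifies two adjacent chambers if the wall between them belongs to $R$, and keeps them adjacent otherwise. By Lemma~\ref{lem:corners} it sends the corner $c'_J$ of $R'$ to $c_J$. Hence $d(c_J,c_{J'})\le d(c'_J,c'_{J'})$, with strict inequality if a wall of $R$ separates $c'_J$ from $c'_{J'}$. If the spreads were equal, all $c'_J$ would lie in one translate $rD$. Then $c'_J=rc_J$ for all $J$, and $R'=rRr^{-1}=R$.
\end{proof}

\begin{prop}[Widely spread groups split]\label{prop:split}
There is a finite set $E\subseteq W$ of elements of infinite order with the following property. If $R$ is full and $\sigma(R)$ is large enough, then $S_R$ has a separating subset which is centralized by a $W$-conjugate of an element of $E$.
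\end{prop}

\begin{proof}
Let $K\le W$ be a finite index subgroup acting freely on $X$ with directly special quotient $Z$, and let $\nu$ be the number of vertices of $Z$. The nontrivial elements of $K$ that move some vertex by at most $\nu$ form finitely many conjugacy classes. Let $E$ be a set of representatives.

Given $m$, if $\sigma(R)$ is large enough there is a partition $\J=\J_1\sqcup\J_2$ into nonempty sets such that at least $m$ walls separate the corners indexed by $\J_1$ from those indexed by $\J_2$. These walls do not belong to $R$, since all corners lie in $D$. Put
\[ S_i=\bigcup_{J\in\J_i}c_JJc_J^{-1}\qquad\text{and}\qquad C=S_1\cap S_2 . \]
The wall of any $r\in C$ is adjacent to a corner of each kind. So each of our $m$ walls crosses it.

For $r\in C$, let $X_r$ be one side of the carrier of the hyperplane of $r$. This convex subcomplex is crossed exactly by the hyperplanes that cross that of $r$. Recall that the gate projection of one convex subcomplex to another is convex, and is crossed exactly by the hyperplanes crossing both. Project $X$ successively to the $X_r$, $r\in C$. The result is a convex subcomplex $Y$ crossed exactly by those hyperplanes that cross every $X_r$. There are at least $m$ of them. As $X$ has bounded valence, for large $m$ there is a geodesic of length $\nu$ in $Y$. It has a subpath $\gamma$ from a vertex $y$ to $zy$, with $1\ne z\in K$. So $z$ is conjugate to an element of $E$.

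We claim that $z$ commutes with each $r\in C$. Let $\beta$ be a geodesic from $y$ to its gate $y_r$ in $X_r$. A hyperplane of $\beta$ separates $y$ from $X_r$. It therefore misses $Y$ and separates $Y$ from $X_r$. So it crosses every hyperplane of $\gamma$. Hence the labels $a$ of $\gamma$ and $b$ of $\beta$ commute, and Lemma~\ref{lem:imitator} gives
\[ zy_r=(zy)\cdot b=y\cdot ab=y\cdot ba=y_r\cdot a . \]
Every letter of $a$ crosses the image in $Z$ of the hyperplane of $r$. As $Z$ is directly special, such a letter preserves the vertex set of $X_r$. Thus $zy_r$ is adjacent to the hyperplanes of both $r$ and $zrz^{-1}$. These have the same label, so they coincide. This proves the claim.

The centralizer of $c_JJc_J^{-1}$ is finite, so $C$ contains none of these sets. Hence $S_1\setminus C$ and $S_2\setminus C$ are nonempty. By Lemma~\ref{lem:corners} they partition $S_R\setminus C$, and no edge of the defining graph joins them.
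\end{proof}

\subsection{Rigid regions}\label{sub:rigid}

\begin{thm}[Profinite isomorphisms are limits of isomorphisms]\label{thm:rigid}
Suppose that every separating subset of $S$ has finite centralizer. Let $W'$ be a Coxeter group. Then every isomorphism $\varphi\colon\wh{W'}\to\wh W$ is a limit of isomorphisms $W'\to W$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:visual}, the hypothesis holds for every Coxeter generating set of $W$.

\smallskip\noindent\emph{Claim. If full embeddings $h_n\colon W\to W$ converge to an automorphism of $\wh W$, then the groups $R_n=h_n(W)$ have bounded spread.}

Suppose not. By Lemma~\ref{lem:corners}, the systems $(R_n,S_{R_n})$ have bounded rank and take their finite labels from those of $S$. So they have finitely many types. Apply Proposition~\ref{prop:split} and pass to a subsequence. We get a fixed system $(W^\circ,S^\circ)$, a separating subset $C\subseteq S^\circ$, an element $z\in E$, isomorphisms $e_n\colon W^\circ\to R_n$, and elements $x_n\in W$ such that $x_nzx_n^{-1}$ centralizes $e_n(C)$.

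Write $e_n=h_n\alpha_n$ with isomorphisms $\alpha_n\colon W^\circ\to W$. By compactness we may assume that $x_n\to x$ in $\wh W$ and that the $\alpha_n$ converge to an isomorphism of completions. Then the $e_n$ converge to an isomorphism $\psi\colon\wh{W^\circ}\to\wh W$. The element $\psi^{-1}(xzx^{-1})$ has infinite order and centralizes $C$. By Lemma~\ref{lem:conj}, the centralizer of $C$ in $W^\circ\cong W$ is infinite. This contradiction proves the claim.

\smallskip
Take $(f_n,g_n)$ from Theorem~\ref{thm:matching} and put $h_n=f_ng_n$, so that $h_n\to\mathrm{id}$. Suppose that infinitely many $h_n$ are not onto. By the claim, infinitely many of them have images conjugate to that of a single one, say $h$. For large $n$ the group $h_n(W)$ maps onto any given finite quotient of $W$. Hence $h(W)$ is dense in $\wh W$, and $\wh h$ is an automorphism by the Hopf property. So a subsequence of the powers $h^k$ converges to an automorphism. But $\sigma(h^k(W))\to\infty$ by Lemma~\ref{lem:spread}, contradicting the claim.

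Thus for large $n$ the map $h_n$ is onto, and $f_n$ is an isomorphism.
\end{proof}

\begin{cor}[No new automorphisms]
If moreover $\Out(W)$ is finite, then $\Out(W)\to\Out(\wh W)$ is an isomorphism.
\end{cor}

\begin{proof}
The image is finite and dense. The map is injective by Lemma~\ref{lem:conj}, applied to $S$.
\end{proof}

\begin{cor}[One-ended hyperbolic groups]\label{cor:oneended}
Let $W$ be hyperbolic and one-ended. Then Theorem~\ref{thm:rigid} applies to $W$. Moreover, every full embedding $h\colon W\to W$ is onto.
\end{cor}

\begin{proof}
Let $C$ be a finite set of involutions in $W$ with infinite centralizer. That centralizer contains an element $z$ of infinite order, and $\langle z\rangle$ has finite index in $C_W(z)\supseteq C$. So the centre of $\langle C\rangle$ has finite index. By Schur's theorem its commutator subgroup is finite. So is its abelianization, and hence $\langle C\rangle$ is finite.

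As $W$ does not split over a finite group, the first assertion follows. If $h$ were not onto, Lemma~\ref{lem:spread} and Proposition~\ref{prop:split} would likewise split some $h^k(W)\cong W$ over a finite group.
\end{proof}

The second assertion is an instance of the co-Hopf property of one-ended hyperbolic groups, which goes back to Sela \cite{Sel} in the torsion-free case.

\begin{prop}[Even groups]\label{prop:even}
If all finite labels of $(W,S)$ are even, then $W$ is profinitely rigid.
\end{prop}

\begin{proof}
Let $\wh{W'}\cong\wh W$. Take a matching $(f,g)$ and put $R=f(W')$. By Lemma~\ref{lem:corners} the finite labels of $S_R$ are even as well. In an even system distinct generators are not conjugate. So there is a surjection $\tau\colon S_R\to S$ sending each element to the generator conjugate to it.

Two involutions of $R$ that are conjugate in $W$ are conjugate in $R$, as one sees by applying $g$. Hence $\tau$ is injective. It takes $c_JJc_J^{-1}$ to $J$ and preserves the labels there. A pair has finite label exactly when it lies in a maximal spherical subset. So $\tau$ preserves all labels, and $W'\cong R\cong W$.
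\end{proof}

This completes the proof of Theorem~\ref{thm:A}.

\subsection{Counting homomorphisms and the profinite isomorphism problem}

For any Coxeter group $W$, fix a tree of groups as in Theorem~\ref{thm:visual}, with Bass--Serre tree $\T$. The infinite vertex stabilizers are the \emph{factors} of $W$. Every one-ended subgroup lies in a factor, and distinct factors have finite intersection. A subgroup is \emph{small} if it is finite or a factor.

\begin{dfn}[Local matchings]
A \emph{local matching} is a pair of homomorphisms $f\colon W'\to W$ and $g\colon W\to W'$ such that
\begin{enumerate}[(a)]
\item on each finite subgroup, $fg$ and $gf$ agree with inner automorphisms, and
\item $f$ and $g$ map factors onto factors, and induce mutually inverse bijections on conjugacy classes of factors.
\end{enumerate}
\end{dfn}

Coxeter groups are Hopfian. So the maps in a local matching are injective on small subgroups, and they induce mutually inverse bijections on conjugacy classes of small subgroups.

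\begin{lem}[Factors are matched]\label{lem:factors}
If $W$ is hyperbolic, then every matching $(f,g)$ between $W$ and a Coxeter group $W'$ is a local matching.
\end{lem}

\begin{proof}
The group $W'$ contains no $\Z^2$, so it is hyperbolic and the situation is symmetric. Let $h=fg$, and let $V$ be a factor of $W$, fixing $p\in\T$. We show that $h(V)$ is conjugate to $V$.

Being one-ended, $h(V)$ fixes a vertex $p'$. Let $M$ be a maximal finite subgroup of $V$, and write $h(M)=wMw^{-1}$. Then $M$ fixes the geodesic from $p$ to $w^{-1}p'$. We claim:
\begin{equation}\label{eq:return}
\text{if $xp$ lies on this geodesic, then $x^{-1}Mx$ is $V$-conjugate to $M$.}
\end{equation}
This holds at $p$. Suppose it holds at $xp$, and that the geodesic continues along an edge $\varepsilon$. The stabilizer of $\varepsilon$ is a finite subgroup of $xVx^{-1}$ containing $M$, so it equals $M$. As $W\backslash\T$ is a tree, the next visit to the orbit of $p$, if there is one, comes along an edge $y\varepsilon$ and arrives at $yxp$. Then $M\le yMy^{-1}$, so $y$ normalizes $M$. Thus \eqref{eq:return} holds at $yxp$, and the claim follows.

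Suppose that $p'\notin Wp$. Let $e$ be the edge of $W\backslash\T$ leading from the image of $p$ towards that of $p'$. The geodesic leaves $Wp$ for the last time along a lift of $e$, whose stabilizer is $M$. The lifts of $e$ at $p$ form one $V$-orbit, and $e$ does not depend on $M$. So by \eqref{eq:return} all maximal finite subgroups of $V$ are conjugate in $V$. This is impossible for an infinite Coxeter group, by Theorem~\ref{thm:finite}.

Hence $p'=up$ for some $u\in W$. By \eqref{eq:return} with $x=w^{-1}u$, the map $v\mapsto u^{-1}h(v)u$ is a full embedding $V\to V$. By Corollary~\ref{cor:oneended} it is onto.

Finally, $g(V)$ lies in a factor $V'$, and $f(V')$ lies in a factor which contains the factor $h(V)$. So $f(V')=h(V)$ and $g(V)=V'$. By symmetry, (b) holds.
\end{proof}

For a small subgroup $P\le W$, let $n_W(P)$ be the number of edges minus the number of vertices of $W\backslash\T$ whose group is conjugate to $P$.

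\begin{lem}[Multiplicities are matched]\label{lem:mult}
If $(f,g)$ is a local matching, then $n_{W'}(P')=n_W(f(P'))$ for all small $P'\le W'$.
\end{lem}

\begin{proof}
For a factor both sides equal $-1$. For a finite group $C\le W$, consider the pairs $(C_1,P)$ with $C_1$ conjugate to $C$, $P$ small and $C_1\lneq P$. Take the equivalence relation generated by simultaneous conjugation and by $(C_1,P)\sim(C_1,P_1)$ for $P\le P_1$. Let $\kappa_W(C)$ be the number of classes. We show that $n_W(C)=\kappa_W(C)-1$.

Let $\Delta$ be the quotient of the fixed subtree $\T^C$ by $N_W(C)$. Let $\Delta^+$ be the subgraph coming from the vertices and edges whose stabilizers properly contain $C$. Small subgroups have nonempty connected fixed sets, and all stabilizers are small. So sending $(C,P)$ to the component containing the image of $\T^P$ gives a bijection from the classes to the components of $\Delta^+$.

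The vertices and edges outside $\Delta^+$ correspond bijectively to those of $W\backslash\T$ whose group is conjugate to $C$. Each such edge is the only edge of $\Delta$ above its image in the tree $W\backslash\T$, so it lies on no cycle. Contracting the components of $\Delta^+$ therefore leaves a finite tree. Counting its edges and vertices gives $n_W(C)-\kappa_W(C)=-1$.

Now let $C'\le W'$ be finite. The map $f$ sends pairs for $C'$ to pairs for $f(C')$ and respects equivalence. Every pair for $f(C')$ is conjugate to an image, because $f$ is bijective on classes of small subgroups. So $\kappa_{W'}(C')\ge\kappa_W(f(C'))$. The map $g$ gives the reverse inequality.
\end{proof}

\begin{prop}[Counting]\label{prop:count}
If there is a local matching between Coxeter groups $W$ and $W'$, then $\wh W\cong\wh{W'}$.
\end{prop}

\begin{proof}
Fix a finite group $Q$. A \emph{pattern} $\xi$ on $W$ assigns to each small subgroup $P$ a $Q$-conjugacy class $\xi_P$ of homomorphisms $P\to Q$, compatibly with restriction and with conjugation in $W$. It is determined by its values on the vertex groups, so there are finitely many patterns. Let $z_\xi(P)$ be the order of the centralizer in $Q$ of the image of a member of $\xi_P$.

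Every homomorphism $W\to Q$ has a pattern. We count those with pattern $\xi$ by defining them one vertex group at a time. At a first vertex $v_0$ there are $|Q|/z_\xi(W_{v_0})$ choices. At a further vertex $v$, reached along an edge $e$, the restriction to $W_e$ is prescribed, and there are $z_\xi(W_e)/z_\xi(W_v)$ choices. Therefore
\[ |\Hom(W,Q)|=|Q|\sum_\xi\prod_{[P]}z_\xi(P)^{n_W(P)}, \]
where $[P]$ runs over the conjugacy classes of small subgroups.

Composition with $f$ gives a map $f^*$ from patterns on $W$ to patterns on $W'$, with $z_{f^*\xi}(P')=z_\xi(f(P'))$. It is injective, since every small subgroup of $W$ is conjugate to some $f(P')$. The same holds for $g^*$, so $f^*$ is bijective. By Lemma~\ref{lem:mult} we get $|\Hom(W,Q)|=|\Hom(W',Q)|$. By induction on $|Q|$, the numbers of epimorphisms agree as well. So $W$ and $W'$ have the same finite quotients.
\end{proof}

\begin{thm}[Classification]\label{thm:class}
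Let $W$ and $W'$ be Coxeter groups, with $W$ hyperbolic. The following are equivalent.
\begin{enumerate}[(i)]
\item $\wh W\cong\wh{W'}$.
\item There is a matching between $W$ and $W'$.
\item There is a local matching between $W$ and $W'$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine Theorem~\ref{thm:matching}, Lemma~\ref{lem:factors} and Proposition~\ref{prop:count}.
\end{proof}

\begin{cor}[Decidability]\label{cor:decide}
There is an algorithm which takes two Coxeter matrices, at least one of which defines a hyperbolic group, and decides whether the two groups have isomorphic profinite completions.
\end{cor}

\begin{proof}
The maximal spherical subsets and the trees of groups can be read off the matrices. A local matching is then witnessed by finitely many words and finitely many identities between them. The words give the images of the generators, a conjugator for each maximal spherical subset, and a conjugator for each infinite vertex group. They also express the generators of each image of such a vertex group, and those of the factor it should equal, in terms of one another. So we can search for a local matching. In parallel, we search for a finite group that is a quotient of exactly one of the two groups. By Theorem~\ref{thm:class}, exactly one search succeeds.
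\end{proof}

This completes the proof of Theorem~\ref{thm:B}.

\section{Earlier results and open questions}\label{sec:history}

\subsection{Previously charted regions}
Bridson, Conder and Reid \cite{BCR} distinguished Fuchsian groups by their finite quotients, and Santos Rego and Schwer \cite{SRS} built on this for Coxeter groups of rank at most three. Kropholler and Wilkes \cite{KW} distinguished right-angled Coxeter groups from each other. Corson, Hughes, M\"oller and Varghese \cite{CHMV} distinguished them from all other Coxeter groups.

The work closest to ours is \cite{HMV}, which also shows that hyperbolicity and the number of ends are profinite invariants among Coxeter groups. Theorem~\ref{thm:A}(i) contains the polygon and simplex groups treated there, as well as the hyperbolic virtually surface groups about which that paper asks. Theorem~\ref{thm:A}(iii) contains the right-angled groups and the groups of \cite{HMV} whose labels are divisible by four.

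The recent preprints \cite{Xu,Hou} concern profinite rigidity of real hyperbolic lattices. Their scope meets ours in reflection groups of compact hyperbolic polytopes. For the twist conjecture and the abstract isomorphism problem we refer to Fioravanti's preprint \cite{Fio}.

Profinite completions of graphs of finite groups were compared by Grunewald and Zalesskii \cite{GZ}. Mutual embeddings that respect finite subgroups play a role similar to our matchings in Andr\'e's work on the first-order theory of virtually free groups \cite{And}.

\subsection{Coset systems}
The Herwig--Lascar theorem is closely related to a theorem of Ash \cite{Ash}. It extends the Ribes--Zalesskii theorem on products of subgroups of free groups \cite{RZ93}, which corresponds to a system whose unknowns are arranged in a cycle. For convex-cocompact subgroups of virtually special groups, separability of products is due to Shepherd \cite{She24}. Theorem~\ref{thm:tame} allows arbitrary finite graphs of conditions when the action is cocompact. We need this because a Coxeter diagram can be any graph.

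\subsection{What remains in the dark}
Our proof of Theorem~\ref{thm:approx} needs a cocompact action on the Niblo--Reeves complex, which fails when the system is not affine-free.

\begin{qst}[Affine subdiagrams]\label{q:affine}
Does Theorem~\ref{thm:approx} hold for every Coxeter group $W$?
\end{qst}

The counting argument uses splittings over finite groups only. Outside the hyperbolic case, Proposition~\ref{prop:split} can produce splittings over infinite groups, and these may cross each other.

\begin{qst}[Matchings in general]
Do any two Coxeter groups that admit a matching have isomorphic profinite completions?
\end{qst}

\end{document}
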